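\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
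\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\DeclarePairedDelimiter\av{\langle}{\rangle}

\title[Magic and multimagic squares]{The number of magic squares\\ and the existence of multimagic squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic number of magic squares. The integers $1,\dots,n^2$ can be arranged in an $n\times n$ array with equal sums along all rows, all columns and both diagonals in
\[
\frac{n}{e}\Big(\frac{6}{\pi n^5}\Big)^{n}(n^2)!\,\Big(1-\frac{98}{75n}+o(n^{-1})\Big)
\]
ways. For every fixed $K$, we also find the asymptotic number of $K$-multimagic squares, which stay magic when their entries are raised to any of the powers $1,\dots,K$. As a consequence, a $K$-multimagic square of large order $n$ exists if and only if $p^{a+1}>K+1$ for every prime power $p^a$ that exactly divides $n$. The proof treats the characteristic function of the line sums as the partition function of a Gibbs permutation with imaginary cost. Following an idea of Duan, Lyu and Powell, we factor it by matrix scaling into an entropic optimal transport term and a determinant. We establish this factorization for small complex costs and use it to prove a local limit theorem in dimension $2Kn$.
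\end{abstract}

\maketitle

\section{Introduction}

Let $n$ be a positive integer, let $N:=n^2$, and let $\cC:=[n]^2$ be the set of cells of an $n\times n$ array. Its $2n+2$ \emph{lines} are the rows, the columns, and the two diagonals
\[
D_1:=\{(i,i):i\in[n]\},\qquad D_2:=\{(i,n+1-i):i\in[n]\}.
\]
For an integer $K\ge1$, a bijection $\sigma:\cC\to[N]$ is a \emph{$K$-multimagic square} of order $n$ if, for each $k\in[K]$, the sum $\sum_{c\in\ell}\sigma(c)^k$ is the same for all lines $\ell$. The rows partition $\cC$, so this is equivalent to
\begin{align}\label{eq:def}
\sum_{c\in\ell}f(\sigma(c))=\frac1n\sum_{v}f(v)\qquad\text{for all lines $\ell$ and all polynomials $f$ with $\deg f\le K$,}
\end{align}
where $v$ runs over the $N$ entries. For $K=1$ these are the classical \emph{magic squares}. We write $M_K(n)$ for the number of $K$-multimagic squares of order $n$, counting rotations and reflections as different.

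\subsection{Magic and multimagic squares}

How many magic squares are there? Up to the eight symmetries of the array, there is one of order $3$, and Fr\'enicle de Bessy listed the $880$ of order $4$ in the seventeenth century. Schroeppel found in 1973 that there are $275{,}305{,}224$ of order $5$, and the count for order $6$ was announced only recently \cite{Mino}. For larger orders there are Monte Carlo estimates \cite{PW,Trump,KK}. To our knowledge, no asymptotic formula for $M_1(n)$ has been proved.

For larger $K$, even existence is a difficult question. Derksen, Eggermont and van den Essen \cite{DEE} showed that for each $K$ there are $K$-multimagic squares of some orders. There are also arithmetic obstructions: for instance, no $3$-multimagic square has order $n\equiv2\pmod 4$. As far as we know, the set of possible orders has not been determined for any $K\ge3$, even up to finitely many exceptions; see \cite{Boyer} for the known examples.

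\subsection{Gibbs permutations with imaginary cost}\label{sec:intro_gibbs}

Both questions concern the probability that a uniformly random bijection $\sigma$ satisfies \eqref{eq:def}. The left-hand sides of \eqref{eq:def} are linear statistics of $\sigma$. Their joint characteristic function therefore has the form
\begin{align}\label{eq:laplace}
\E\exp\Big(\sum_{c\in\cC}y(c,\sigma(c))\Big)=\frac{\per(e^{y})}{N!},
\end{align}
where $y$ is a purely imaginary $N\times N$ matrix and the exponential is entrywise.

For real $y$, this is the partition function of a Gibbs permutation with cost $-y$. Duan, Lyu and Powell \cite{DLP} analyze it by scaling $e^y$ exactly to a doubly stochastic matrix, the discrete Schr\"odinger bridge. The scaling factors give the value of an entropic optimal transport (EOT) problem, and the permanent that remains is asymptotic to a power of a determinant. Expanding the EOT value to second order in the cost, they obtain a central limit theorem for any fixed number of linear statistics.

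We apply the same factorization with imaginary $y$. In our problem the number of statistics is of order $\sqrt N$, and the relevant costs have size $N^{-1/4}$ instead of $N^{-1/2}$. As a result, the third and fourth derivatives of the EOT value enter the leading constant. We also need the probability of one lattice point, so \eqref{eq:laplace} must be controlled on a whole torus of frequencies.

\subsection{Overview of results}

Theorem~\ref{thm:magic} gives the asymptotics of $M_1(n)$, including the correction of relative order $1/n$. Theorem~\ref{thm:multi} gives the asymptotics of $M_K(n)$ for every fixed $K$. It shows that a simple divisibility condition is the only obstruction to the existence of large $K$-multimagic squares (Corollary~\ref{cor:existence}). The main tool is Theorem~\ref{thm:partition}, a version of the factorization for small complex costs.

\subsection{Organization}

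The results are stated in Section~\ref{sec:results} and compared with earlier work in Section~\ref{sec:background}. Section~\ref{sec:partition} proves Theorem~\ref{thm:partition} and expands the EOT value. Section~\ref{sec:fourier} writes $M_K(n)$ as an integral over a torus, and Section~\ref{sec:minor} shows that only a small part of the torus matters. That part is evaluated in Section~\ref{sec:major}, which completes the proofs.

\subsection{Notation}

We write $[m]:=\{1,\dots,m\}$. The Euclidean norm is $|\cdot|$, and $\norm{t}_{\R/\Z}$ is the distance from $t$ to the nearest integer. The integer $K$ is fixed, and $n$ is large in terms of $K$ unless we say otherwise. Implied constants depend only on $K$. So do the positive constants $C$ (large) and $\kappa$ (small), whose values may change from line to line.

\section{Statement of results}\label{sec:results}

\subsection{Magic squares}

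Our first result counts the classical magic squares.

\begin{theorem}[Number of magic squares]\label{thm:magic}
As $n\to\infty$,
\begin{align}\label{eq:magic}
M_1(n)=\frac{n}{e}\Big(\frac{6}{\pi n^5}\Big)^{n}(n^2)!\,\Big(1-\frac{98}{75n}+O\big(n^{-3/2}\log^3n\big)\Big).
\end{align}
\end{theorem}

Table~\ref{tab:numerics} compares this formula with the numerical data. These data play no role in the proof.

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c}
$n$ & reported value of $M_1(n)/8$ & value given by \eqref{eq:magic}\\ \hline
$5$ & $2.75\times10^{8}$ & $2.25\times10^{8}$\\
$6$ & $1.78\times10^{19}$ & $1.76\times10^{19}$\\
$7$ & $3.80\times10^{34}$ & $3.90\times10^{34}$\\
$8$ & $5.22\times10^{54}$ & $5.20\times10^{54}$\\
$9$ & $7.84\times10^{79}$ & $7.94\times10^{79}$\\
$10$ & $2.41\times10^{110}$ & $2.41\times10^{110}$
\end{tabular}
\medskip
\caption{Magic squares up to symmetry. The middle column comes from exact counts for $n\le6$ and from Monte Carlo estimates for $n\ge7$ \cite{Mino,Trump}. The last column omits the error term in \eqref{eq:magic}.}
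\label{tab:numerics}
\end{table}

\subsection{Multimagic squares}

For general $K$, some orders must be excluded.

\begin{definition}[Admissible orders]
A positive integer $n$ is \emph{$K$-admissible} if $p^{a+1}>K+1$ for every prime $p$ dividing $n$, where $p^a$ is the largest power of $p$ that divides $n$.
\end{definition}

Every $n$ is admissible for $K\le2$. For $3\le K\le6$ the condition says that $n\not\equiv2\pmod4$, and for $K=7$ that $n$ is odd or divisible by $8$.

Let $L_0,L_1,\dots$ be the orthonormal Legendre polynomials on $[0,1]$, with positive leading coefficients, and set
\[
A_K:=\prod_{k=1}^K\frac{(2k)!\,(2k+1)!}{2\pi\,(k!)^2},\qquad
\tau_K:=\sum_{j,k,l=1}^K\Big(\int_0^1L_jL_kL_l\Big)^2 .
\]
Thus $A_1=6/\pi$ and $\tau_1=0$, while $A_2=2160/\pi^2$ and $\tau_2=688/245$.

\begin{theorem}[Number of multimagic squares]\label{thm:multi}
Fix $K\ge1$. If $n$ is not $K$-admissible, then $M_K(n)=0$. As $n\to\infty$ through $K$-admissible integers,
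\begin{align}\label{eq:multi}
M_K(n)=e^{-K-\tau_K/6}\,n^K\Big(\frac{A_K}{n^{K(2K+3)}}\Big)^{n}(n^2)!\,\Big(1+O\big(n^{-1/2}\log^5n\big)\Big).
\end{align}
\end{theorem}

The right-hand side of \eqref{eq:multi} is positive for large $n$, which gives the following.

\begin{corollary}[Existence]\label{cor:existence}
For every $K$ there is $n_0(K)$ such that a $K$-multimagic square of order $n\ge n_0(K)$ exists if and only if $n$ is $K$-admissible.
\end{corollary}

For example, there are $K$-multimagic squares of every sufficiently large prime order, and $6$-multimagic squares of every sufficiently large order $n\not\equiv2\pmod4$.

\begin{remark}[Size of the threshold]
We do not compute $n_0(K)$. It must grow at least exponentially, by an argument of the kind used in \cite{Boyd}. Since $(-1)^v=\sum_k(-2)^k\binom vk$, the row sums of $(-1)^{\sigma(c)}$ in a $K$-multimagic square are congruent modulo $2^{K+1}$. If $n<2^K$, they are therefore equal. For odd $n>1$ this is impossible, because their total is $-1$.
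\end{remark}

\subsection{Partition function asymptotics for complex costs}

Let $m\ge2$. We regard complex $m\times m$ matrices as functions $f(c,v)$ of a row index $c$ and a column index $v$. Except inside determinants and traces, products and exponentials of such matrices are entrywise, and $1$ is the all-ones matrix. Let $\av f$ be the average of all entries of $f$. A matrix is \emph{separable} if it has the form $a(c)+b(v)$. The projection onto separable matrices is
\[
(Pf)(c,v):=\frac1m\sum_{v'}f(c,v')+\frac1m\sum_{c'}f(c',v)-\av f .
\]
We measure costs in the projective tensor norm
\[
\norm f_*:=\inf\Big\{\sum_r\norm{a_r}_\infty\norm{b_r}_\infty:\ f(c,v)=\sum_ra_r(c)b_r(v)\Big\}.
\]

\begin{theorem}[Complex partition functions]\label{thm:partition}
Let $y$ be a complex $m\times m$ matrix with $Py=0$ and $\rho:=\norm y_*\le1/40$.
\begin{enumerate}[label=(\roman*)]
\item There is a unique separable $s$ with $\norm s_*\le1/20$ such that every row and every column of $\xi:=e^{y-s}$ has average $1$. It satisfies $\norm s_*\le12\rho^2$.
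\item Let $\Psi(y):=\av s$ and $\cS:=(\xi-1)/m$. Then, with absolute implied constants,
\begin{align}
\frac{\per(e^y)}{m!}&=e^{m\Psi(y)}\det(I-\cS^\top\cS)^{-1/2}\big(1+O(\rho^3+\rho^2/m)\big),\label{eq:partition}\\
\det(I-\cS^\top\cS)^{-1/2}&=1+\tfrac12\av{y^2}+O(\rho^3).\label{eq:det}
\end{align}
\end{enumerate}
\end{theorem}

For real $y$, the matrix $\xi$ is the density of the Schr\"odinger bridge with cost $-y$ and uniform marginals, and $-\Psi(y)$ is the EOT value. In our application the determinant tends to $1$. It contributes $-1/n$ to the correction term in \eqref{eq:magic}.

\section{Background and discussion}\label{sec:background}

\subsection{Counting arrays with prescribed line sums}

Much of the rigorous literature on counting magic squares does not require the entries to be $1,\dots,n^2$. For fixed $n$, the number of squares with nonnegative integer entries and line sum $t$ is a quasi-polynomial in $t$ \cite{BCCG}, and this remains true when the entries must be distinct \cite{BZ}. These results do not give asymptotics as $n$ grows. When repetitions are allowed and the diagonals are ignored, the arrays are contingency tables, whose asymptotic number was found by Canfield and McKay \cite{CM} and by Barvinok and Hartigan \cite{BH}.

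Our overall scheme, a Gaussian integral with cubic and quartic corrections, is that of \cite{CM,BH}. In those papers the entries are independent before conditioning, so the characteristic function is a product over the cells. The requirement that each value occur exactly once replaces the product by a permanent.

The classical construction from two orthogonal Latin squares accounts for very few magic squares. There are $((1+o(1))n/e^2)^{n^2}$ Latin squares \cite[Chapter~17]{vLW}, so by Theorem~\ref{thm:magic} it produces a fraction at most $e^{-(3+o(1))n^2}$ of them.

\subsection{Existence of multimagic squares}

The first $2$- and $3$-multimagic squares are due to Pfeffermann and Tarry; see \cite{Boyer} for the history and for the many later constructions, especially for $K=2$. The constructions for general $K$ in \cite{DEE,ZCL} are algebraic and give orders of a special multiplicative form. Flores \cite{Fl1,Fl2} used the circle method to find $K$-multimagic arrays of distinct integers for all orders $n>2K(K+1)$. There the order is fixed and the range of the entries tends to infinity, so the entries need not be consecutive.

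Our proof is not constructive. The idea of proving that a combinatorial structure exists by means of a local limit theorem, subject only to divisibility conditions, was developed by Kuperberg, Lovett and Peled \cite{KLP} for sums of independent vectors. Eberhard, Manners and Mrazovi\'c \cite{EMM} applied Fourier analysis to a different counting problem for bijections.

\subsection{Permanents and Gibbs permutations}

The determinantal approximation for permanents of doubly stochastic matrices is due to McCullagh \cite{McC}. Tripathi \cite{Tri} applied it to partition functions of Mallows type, and Li \cite{Li} proved a related expansion near the all-ones matrix in order to count Latin rectangles. From \cite[Sections~7 and~8]{DLP} we take the plan of scaling exactly and then reading off the law of linear statistics from the derivatives of the EOT value. The results of \cite{DLP} concern real costs, so we prove Theorem~\ref{thm:partition} directly.

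That permanents do not vanish near the all-ones matrix is a theorem of Barvinok, and their representation by Gaussian integrals is standard; see \cite[Chapter~3]{Bar} for both. Section~\ref{sec:minor} uses two further known devices. One is differencing of polynomial phases, which goes back to Weyl. The other is bounding the characteristic function of a permutation statistic by pairing rows; compare \cite{Roos}.

\section{Proof of the partition function asymptotics}\label{sec:partition}

The following properties are immediate from the definitions:
\[
\norm f_\infty\le\norm f_*,\qquad\norm{fg}_*\le\norm f_*\norm g_*,\qquad\norm{Pf}_*\le3\norm f_*,\qquad\av{f\,Pg}=\av{g\,Pf}.
\]
Moreover, the sum of the singular values of $f$ is at most $m\norm f_*$, by the triangle inequality for the trace norm.

\subsection{Permanents of centered matrices}

\begin{lemma}\label{lem:centered}
Let $B$ be a complex $m\times m$ matrix with zero row and column sums and with $\beta:=\norm B_*\le1/10$. Then
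\[
\frac{\per(1+B)}{m!}=1+\frac{m}{2(m-1)}\av{B^2}+O(\beta^3).
\]
\end{lemma}

\begin{proof}
We may assume that $B\neq0$. Let $p_k$ be the sum of the permanents of all $k\times k$ submatrices of $B$, with $p_0=1$. Then
\begin{align}\label{eq:subper}
\frac{\per(1+B)}{m!}=\sum_{k=0}^m\frac{p_k}{m(m-1)\cdots(m-k+1)}.
\end{align}
Since the row and column sums vanish, $p_1=0$, and inclusion--exclusion gives $p_2=\frac12m^2\av{B^2}$.

To bound the other terms, take a singular value decomposition $B(c,v)=\sum_j\lambda_ja_j(c)b_j(v)$, with $\lambda_j>0$ and orthonormal families $(a_j)$ and $(b_j)$. Each $a_j$ is a linear combination of columns of $B$, and each $b_j$ is a linear combination of rows. Hence all these vectors have coordinate sum zero. Let $(g_j)$ be independent standard complex Gaussians, let $\zeta\in\mathbb C$, and put
\[
X:=\zeta\sum_j\sqrt{\lambda_j}\,g_ja_j,\qquad Y:=\zeta\sum_j\sqrt{\lambda_j}\,\overline{g_j}\,b_j .
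\]
Then $\E X_cY_v=\zeta^2B(c,v)$ and $\E X_cX_{c'}=\E Y_vY_{v'}=0$. By Wick's formula,
\[
\sum_kp_k\zeta^{2k}=\E\prod_c(1+X_c)\prod_v(1+Y_v).
\]
We have $|1+w|\le\exp(\operatorname{Re}w+|w|^2/2)$ for $w\in\mathbb C$, and $\sum_cX_c=\sum_vY_v=0$. Since $\sum_j\lambda_j\le m\beta$, it follows for $|\zeta|^2=1/(2m\beta)$ that
\[
\Big|\sum_kp_k\zeta^{2k}\Big|\le\E\exp\Big(|\zeta|^2\sum_j\lambda_j|g_j|^2\Big)=\prod_j\big(1-|\zeta|^2\lambda_j\big)^{-1}\le2 .
\]
Cauchy's estimate now gives $|p_k|\le2(2m\beta)^k$. The $k$th denominator in \eqref{eq:subper} is at least $(m!)^{k/m}\ge(m/e)^k$. So the terms with $k\ge3$ contribute at most $2\sum_{k\ge3}(2e\beta)^k=O(\beta^3)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:partition}}]
(i) We prove this part for all $\rho\le1/20$. The condition on $\xi$ is $P(\xi-1)=0$. As $Py=0$ and $Ps=s$, it is equivalent to
\begin{align}\label{eq:fixed}
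s=P\big(e^{y-s}-1-(y-s)\big).
\end{align}
On the ball $\norm s_*\le1/20$, the right-hand side has Lipschitz constant at most $3(e^{1/10}-1)<1/3$ in $s$. This gives uniqueness. If $\norm s_*\le\rho$, the right-hand side has norm at most $3(e^{2\rho}-1-2\rho)\le12\rho^2\le\rho$. So the iteration started at $s=0$ converges to a solution with $\norm s_*\le12\rho^2$.

(ii) Write $s(c,v)=a(c)+b(v)$. Then $\sum_ca(c)+\sum_vb(v)=m\av s$, and hence $\per(e^y)=e^{m\Psi(y)}\per(\xi)$. The matrix $B:=\xi-1$ has zero row and column sums. Moreover, $\norm B_*\le e^{2\rho}-1\le1/10$ and $\norm{B-y}_*=O(\rho^2)$. Lemma~\ref{lem:centered} gives
\[
\per(\xi)/m!=1+\tfrac12\av{y^2}+O(\rho^3+\rho^2/m).
\]
The singular values of $\cS$ have sum $O(\rho)$, so
\[
-\tfrac12\log\det(I-\cS^\top\cS)=\tfrac12\operatorname{tr}(\cS^\top\cS)+O(\rho^4)=\tfrac12\av{B^2}+O(\rho^4).
\]
This proves \eqref{eq:det}, and with it \eqref{eq:partition}.
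\end{proof}

\subsection{Higher-order expansion of the EOT value}

\begin{prop}\label{prop:expansion}
In the setting of Theorem~\ref{thm:partition}, $\Psi(ty)=\sum_{k\ge2}\Psi_k(y)t^k$ for complex $|t|\le1$, where $|\Psi_k(y)|\le(20\rho)^k$. With $s_2:=\frac12P(y^2)$ and $s_3:=P(\frac16y^3-ys_2)$,
\begin{gather}
\Psi_2=\tfrac12\av{y^2},\qquad\Psi_3=\tfrac16\av{y^3},\qquad\Psi_4=\tfrac1{24}\av{y^4}-\tfrac12\av{s_2^2},\label{eq:psi234}\\
\Psi_6=\av[\big]{\tfrac1{720}y^6-\tfrac1{24}y^4s_2+\tfrac14y^2s_2^2-\tfrac16s_2^3-\tfrac12s_3^2}.\label{eq:psi6}
\end{gather}
\end{prop}

\begin{proof}
Replace $y$ by $ty$ in \eqref{eq:fixed}. The iterates are entire in $t$ and converge uniformly for $|t|\rho\le1/20$. So the solution $s(t)$ is holomorphic inside this disc and has norm at most $1/20$. Cauchy's estimate gives the bound on $\Psi_k$. Comparing coefficients in \eqref{eq:fixed} shows that $s(t)=t^2s_2+t^3s_3+O(t^4)$.

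Put $s':=t^2s_2+t^3s_3$, $r:=s'-s(t)$ and $\xi_t:=e^{ty-s(t)}$. Since $r$ is separable and $P\xi_t=1$, we have $\av{\xi_t}=1$ and $\av{\xi_tr}=\av r$. Therefore
\[
\av{s'+e^{ty-s'}-1}=\Psi(ty)+\av{\xi_t(e^{-r}-1+r)}=\Psi(ty)+O(t^8).
\]
We obtain \eqref{eq:psi234} and \eqref{eq:psi6} by expanding the left-hand side and using
\[
\av{ys_2}=\av{ys_3}=0,\qquad\av{y^2s_2}=2\av{s_2^2},\qquad\av{(\tfrac16y^3-ys_2)s_3}=\av{s_3^2}.\qedhere
\]
\end{proof}

\section{The Fourier representation}\label{sec:fourier}

Condition \eqref{eq:def} is unchanged when all entries are shifted by a constant. From now on the entries are $\cV:=\{0,\dots,N-1\}$, and $\sigma:\cC\to\cV$ is a uniformly random bijection.

\subsection{Divisibility and Fourier inversion}

\begin{lemma}\label{lem:admissible}
A positive integer $n$ is $K$-admissible if and only if $n$ divides $\binom N{k+1}$ for all $k\in[K]$. If this fails, then $M_K(n)=0$.
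\end{lemma}

\begin{proof}
Let $\nu_p$ be the $p$-adic valuation, and suppose that $a:=\nu_p(n)\ge1$. For $1\le i<p^{2a}$ we have $\nu_p(N-i)=\nu_p(i)$. Since $\binom Nj=\frac Nj\prod_{i=1}^{j-1}\frac{N-i}{i}$, it follows that $\nu_p\binom Nj=2a-\nu_p(j)$ for $1\le j\le p^{2a}$. Hence the least $j\ge1$ with $p^a\nmid\binom Nj$ is $j=p^{a+1}$. This proves the first claim. For the second, take $f(v)=\binom vk$ in \eqref{eq:def}. The left-hand side is an integer, and the right-hand side is $\frac1n\binom N{k+1}$.
\end{proof}

For the rest of the paper, $n$ is large and $K$-admissible. Let $W_0,W_1,\dots$ be the orthonormal polynomials for the uniform probability measure on $\cV$, with positive leading coefficients, and put $W:=(W_1,\dots,W_K)$. Thus $W$ has mean zero and identity covariance. The moments of $v/N$ are Riemann sums, so the Gram--Schmidt process gives
\begin{align}\label{eq:legendre}
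W_k(v)=L_k(v/N)+O(1/N),\qquad v\in\cV,\ k\in[K].
\end{align}
In particular, $|W|\le C$. By the classical formula for the norms of the discrete Chebyshev polynomials \cite[Section~2.8]{Sz}, $W_k(v)$ equals $h_k^{-1}\binom vk$ plus terms of lower degree, where
\begin{align}\label{eq:hk}
h_k^2=\frac{(k!)^2}{(2k)!\,(2k+1)!}\prod_{j=1}^k(N^2-j^2).
\end{align}
By \eqref{eq:def}, $\sigma$ is $K$-multimagic if and only if the vector $X_\ell:=\sum_{c\in\ell}W(\sigma(c))$ vanishes for every line $\ell$.

Let $b(v):=\big(\binom v1,\dots,\binom vK\big)\in\Z^K$. Its mean $\bar b$ has coordinates $\frac1N\binom N{k+1}$, so $n\bar b\in\Z^K$ by Lemma~\ref{lem:admissible}. We have $W=\mathbf M(b-\bar b)$ for a triangular matrix $\mathbf M$ with diagonal entries $h_k^{-1}$. Hence each $X_\ell$ lies in the lattice $\mathbf M\Z^K$. Define
\[
\Lambda:=\{x\in\R^K:\mathbf M^\top x\in2\pi\Z^K\},\qquad\TT:=\R^K/\Lambda,\qquad V:=\operatorname{vol}(\TT)=(2\pi)^K\prod_{k=1}^Kh_k,
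\]
and let $\norm x_\TT$ be the distance from $x$ to $\Lambda$. We give powers of $\TT$ their Haar probability measure $d\theta$. Fourier inversion yields
\begin{align}\label{eq:inversion}
\frac{M_K(n)}{N!}=\int_{\TT^{2n+2}}F(\theta)\,d\theta,\qquad F(\theta):=\E\exp\Big(\mathrm i\sum_\ell\theta_\ell\cdot X_\ell\Big).
\end{align}
For any lifts of the $\theta_\ell$ to $\R^K$, \eqref{eq:laplace} gives
\begin{align}\label{eq:Fper}
F(\theta)=\frac1{N!}\per\big(e^{\mathrm i\,x_c\cdot W(v)}\big)_{c\in\cC,\,v\in\cV},\qquad x_c:=\sum_{\ell\ni c}\theta_\ell .
\end{align}
Since $\sum_vW(v)=0$, adding the same vector to every $x_c$ does not change this permanent.

\subsection{The major arc}\label{sec:arc}

Set
\[
\delta:=n^{-1/2}\log n .
\]
If $x\in\Lambda\setminus\{0\}$, then the values of the polynomial $x\cdot W$ on $\cV$ are congruent modulo $2\pi$, and each is taken at most $K$ times. Its variance $|x|^2$ is therefore at least $\kappa N^2$. In particular, balls of radius $1$ in $\TT$ are isometric to Euclidean balls.

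Call $(\theta_1,\dots,\theta_m)\in\TT^m$ a \emph{cluster} if $\norm{\theta_i-\theta_j}_\TT\le\delta$ for all $i,j$. A cluster has lifts of the form $\theta_0+u_i$, where $|u_i-u_j|\le\delta$ for all $i,j$, and $u$ is a uniquely determined element of
\[
H_m:=\Big\{u\in(\R^K)^m:\sum_iu_i=0\Big\}.
\]
Note that $|u_i|\le\delta$. The map $u\mapsto(u_i-u_1)_{i\ge2}$ on $H_m$ has Jacobian $m^{K/2}$ with respect to Euclidean volume. So for a function $\varphi$ of $u$,
\begin{align}\label{eq:cluster}
\int_{\text{clusters}}\varphi\,d\theta=V^{-(m-1)}m^{K/2}\int_{H_m}\varphi(u)\,\1\Big(\max_{i,j}|u_i-u_j|\le\delta\Big)\,du .
\end{align}
If $\varphi(u)=\exp(-\frac\lambda2\sum_i|u_i|^2)$ and the indicator is omitted, the right-hand side equals
\[
J_m(\lambda):=V^{-(m-1)}m^{K/2}(2\pi/\lambda)^{K(m-1)/2}.
\]

The \emph{major arc} $\fM\subset\TT^{2n+2}$ is the set on which the row variables form a cluster, the column variables form a cluster, and $\norm{\theta_{D_1}}_\TT,\norm{\theta_{D_2}}_\TT\le2\delta$. On $\fM$, let $u,w\in H_n$ describe the two clusters, and let $z_1,z_2$ be the shortest lifts of $\theta_{D_1},\theta_{D_2}$. After subtracting their mean, the vectors in \eqref{eq:Fper} become
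\begin{align}\label{eq:x}
x_c=u_i+w_j+d_1(c)z_1+d_2(c)z_2\quad\text{for }c=(i,j),\qquad d_q:=\1_{D_q}-\tfrac1n .
\end{align}
They satisfy $\sum_cx_c=0$ and $|x_c|\le6\delta$. The functions $d_1,d_2$ sum to zero on every row and column. Hence
\begin{align}\label{eq:quadratic}
\sum_c|x_c|^2=n\sum_i|u_i|^2+n\sum_j|w_j|^2+(n-1)\big(|z_1|^2+|z_2|^2\big)-2\cdot\1(n\text{ even})\,z_1\cdot z_2 .
\end{align}
In each of the $K$ coordinates, the form in $(z_1,z_2)$ has determinant $\Delta:=(n-1)^2-\1(n\text{ even})$. Integrating $\exp(-\frac12\sum_c|x_c|^2)$ over all $(u,w,z)$, with the normalization of $d\theta$, therefore gives
\begin{align}\label{eq:G}
G_n:=J_n(n)^2\,\frac{(2\pi)^K}{V^2\Delta^{K/2}}
=n^K\Big(\frac{A_K}{n^{K(2K+3)}}\Big)^n\Big(1+\frac Kn+O(n^{-2})\Big).
\end{align}
The last equality follows from $G_n=n^{2K}\Delta^{-K/2}(2\pi n)^{-Kn}\prod_kh_k^{-2n}$ and \eqref{eq:hk}.

\section{The minor arcs}\label{sec:minor}

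The aim of this section is the following estimate.

\begin{prop}[Minor arcs]\label{prop:minor}
We have $\int_{\TT^{2n+2}\setminus\fM}|F|\,d\theta\le e^{-\kappa\log^2n}\,G_n$.
\end{prop}

A Gaussian bound on $|F|$ with the wrong constant in the exponent would lose a factor $e^{Cn}$, which is too much. We therefore remove the lines whose frequencies are atypical and gain a small factor from each of them. The permanent on the remaining cells is bounded by Theorem~\ref{thm:partition}, with the right constant.

\subsection{Polynomial phases}

Let $\eps:=2^{-K-2}$.

\begin{lemma}\label{lem:weyl}
If $\cU\subset\cV$ and $|\cV\setminus\cU|\le\eps N$, then for all $x\in\R^K$,
\[
\frac1{|\cU|^2}\sum_{v,v'\in\cU}\sin^2\Big(\tfrac12x\cdot\big(W(v)-W(v')\big)\Big)\ge\kappa\min\big\{1,\norm x_\TT^2\big\}.
\]
\end{lemma}

\begin{proof}
Let $\eta^2$ be the left-hand side, with $\eta\ge0$. It suffices to show that $\norm x_\TT\le C\eta$ when $\eta$ is below a small constant. Both sides are $\Lambda$-periodic, so we may assume that $\alpha:=\mathbf M^\top x/(2\pi)$ lies in $[-\frac12,\frac12]^K$. Choose $v'\in\cU$ for which the average over $v$ is at most $\eta^2$, and write
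\[
\frac{x\cdot(W(v)-W(v'))}{2\pi}=f_K(v),\qquad\text{where}\quad f_k(v):=\alpha_0+\sum_{j=1}^k\alpha_j\binom vj
\]
for a suitable $\alpha_0\in\R$. Since $|\sin\pi t|\ge2\norm t_{\R/\Z}$, the Cauchy--Schwarz inequality gives $\sum_{v\in\cU}\norm{f_K(v)}_{\R/\Z}\le\eta N$.

We show that $|\alpha_k|\le C\eta N^{-k}$ for $k=K,K-1,\dots,1$ in turn. Suppose this holds for all indices above $k$. Then $|f_K-f_k|\le C\eta$ on $\cV$, so $\sum_{v\in\cU}\norm{f_k(v)}_{\R/\Z}\le C\eta N$. Let $H:=\lfloor N/(2K)\rfloor$ and $q_1,\dots,q_k\in[H]$. For every $v$,
\[
\sum_{\omega\in\{0,1\}^k}(-1)^{k-\sum_i\omega_i}f_k\Big(v+\sum_i\omega_iq_i\Big)=q_1\cdots q_k\,\alpha_k .
\]
For at least $N/2-2^k\eps N\ge N/4$ integers $v\in[0,N/2)$, all $2^k$ arguments belong to $\cU$. Averaging over these $v$ gives $\norm{q_1\cdots q_k\alpha_k}_{\R/\Z}\le C\eta$.

If $\norm{qt}_{\R/\Z}\le\eta'<1/4$ for all $q\in[H]$, then induction on $q$ shows that $\norm{qt}_{\R/\Z}=q\norm t_{\R/\Z}$ for these $q$. In particular, $\norm t_{\R/\Z}\le\eta'/H$. Applying this to each of $q_1,\dots,q_k$ gives $|\alpha_k|\le C\eta H^{-k}$, which completes the induction.

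It follows that $|f_K-\alpha_0|\le C\eta$ on $\cV$. The standard deviation of $f_K$ on $\cV$ is $|x|/(2\pi)$, so $|x|\le C\eta$.
\end{proof}

\subsection{Removing a set of cells}

Let $\cE\subset\cC$ with $|\cE|\le\eps N$, and put $\cR:=\cC\setminus\cE$. Given real vectors $x_c$ and a set $\cU\subset\cV$ with $|\cU|=|\cR|$, let
\[
F_\cU:=\frac1{|\cR|!}\per\big(e^{\mathrm i\,x_c\cdot W(v)}\big)_{c\in\cR,\,v\in\cU}.
\]
Clearly $|F_\cU|\le1$, and $|F_\cU|$ does not change when the same vector is added to all $x_c$.

\begin{lemma}\label{lem:swap}
Let $F$ and $x_c$ be as in \eqref{eq:Fper}. If $\cE$ contains $t$ disjoint pairs $\{c,c'\}$ with $\norm{x_c-x_{c'}}_\TT\ge\delta$, then
$|F|\le e^{-\kappa t\delta^2}\max_\cU|F_\cU|$.
\end{lemma}

\begin{proof}
Conditioning on the restriction of $\sigma$ to $\cE$ gives
\[
F=\E\Big[\exp\Big(\mathrm i\sum_{c\in\cE}x_c\cdot W(\sigma(c))\Big)F_{\cV\setminus\sigma(\cE)}\Big].
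\]
Exchanging the two entries in any of the pairs preserves both the law of $\sigma$ and the set $\sigma(\cE)$. We average over the $2^t$ choices of exchanges and obtain
\[
|F|\le\max_\cU|F_\cU|\cdot\E\prod_{\{c,c'\}}\Big|\cos\Big(\tfrac12(x_c-x_{c'})\cdot\big(W(\sigma(c))-W(\sigma(c'))\big)\Big)\Big|.
\]
Reveal the entries one pair at a time. At each step, $(\sigma(c),\sigma(c'))$ is a uniformly random pair of distinct elements from a set that omits at most $\eps N$ values. By Lemma~\ref{lem:weyl} and $|\cos|\le1-\frac12\sin^2$, each factor has conditional expectation at most $1-\kappa\delta^2$.
\end{proof}

\begin{lemma}\label{lem:rest}
Suppose that $|x_c|\le2\delta$ for $c\in\cR$, and let $\bar x$ be the mean of these vectors. Then for every $\cU$,
\[
|F_\cU|\le C\exp\Big(-\frac12\Big(1-\frac{C|\cE|}N\Big)\sum_{c\in\cR}|x_c-\bar x|^2+C\sum_{c\in\cR}|x_c|^4\Big).
\]
\end{lemma}

\begin{proof}
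Let $\overline W$ be the mean of $W$ on $\cU$, and put $y(c,v):=(x_c-\bar x)\cdot(W(v)-\overline W)$ on $\cR\times\cU$. Then $Py=0$ and $\norm y_*\le C\delta$. Since $y$ differs from $x_c\cdot W(v)$ by a real separable matrix, $|F_\cU|=|\per(e^{\mathrm iy})|/m!$ with $m:=|\cR|$. The number $\Psi_3(y)$ is real, and $m\delta^5\to0$. So Theorem~\ref{thm:partition} and Proposition~\ref{prop:expansion} give
\[
|F_\cU|\le C\exp\big(-m\Psi_2(y)+m\Psi_4(y)\big)\le C\exp\Big(-\frac m2\av{y^2}+\frac m{24}\av{y^4}\Big).
\]
As $W$ is bounded, its covariance matrix on $\cU$ is $I+O(|\cE|/N)$. Also $\sum_\cR|x_c-\bar x|^4\le16\sum_\cR|x_c|^4$. The claim follows.
\end{proof}

The quartic term in this bound costs only a constant after integration.

\begin{lemma}\label{lem:quartic}
Fix $C_0>0$, and let $n/2\le m,\lambda\le n$. Then
\[
\int_{\textup{clusters in }\TT^m}\exp\Big(-\frac\lambda2\sum_i|u_i|^2+C_0n\sum_i|u_i|^4\Big)d\theta\le C'J_m(\lambda),
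\]
where $C'$ depends only on $K$ and $C_0$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_m$ be independent $\mathcal N(0,\lambda^{-1}I)$ vectors with sample mean $\bar g$, and put $u_i:=g_i-\bar g$. By \eqref{eq:cluster}, it suffices to bound
\[
\E\Big[\exp\Big(C_0n\sum_i|u_i|^4\Big);\ \max_i|u_i|\le\delta\Big].
\]
The event $|\bar g|\le1/n$ is independent of $u$ and has probability at least $\kappa$. So restricting to it changes the expectation by a bounded factor. On this event, $|u_i|\le\delta$ implies $|g_i|\le2\delta$, and $n\sum_i|u_i|^4\le8n\sum_i|g_i|^4+1$. Since $n\delta^4\to0$,
\[
\E\big[e^{8C_0n|g_i|^4};\ |g_i|\le2\delta\big]\le1+16C_0n\,\E|g_i|^4=1+O(C_0/n).
\]
The product of these $m\le n$ factors is bounded.
\end{proof}

\subsection{Summing over the exceptional lines}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:minor}}]
Let $\gamma\in(0,\eps/3]$ be a small constant, to be fixed below. Call two parallel lines (two rows or two columns) \emph{far} if their variables are at distance more than $\delta$ in $\TT$. Given $\theta\notin\fM$, choose a maximal family of disjoint far pairs of rows, and likewise for columns. Let $r$ be the total number of pairs chosen.

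If rows $i$ and $i'$ are far, then $\norm{x_{(i,j)}-x_{(i',j)}}_\TT>\delta$ whenever neither cell is on a diagonal. Thus each far pair of rows contains at least $n-4$ disjoint pairs of cells as in Lemma~\ref{lem:swap}. The same holds for columns.

\emph{Step 1: Many far pairs.} If $r>\gamma n$, then one of the two families contains at least $\lfloor\gamma n/2\rfloor$ pairs. Let $\cE$ be the union of the lines in that many pairs. Lemma~\ref{lem:swap} gives $|F|\le\exp(-\kappa\gamma n\log^2n)$. Since $G_n\ge\exp(-Cn\log n)$ by \eqref{eq:G}, these $\theta$ make a negligible contribution.

\emph{Step 2: Few far pairs.} Now let $r\le\gamma n$. Let $I$ and $J$ be the sets of unpaired rows and columns. By maximality, their variables form clusters, described by $u\in H_{|I|}$ and $w\in H_{|J|}$. Let $D^+$ consist of the diagonal cells and their right-hand neighbors, so that $D^+$ has at most four cells in each row and column. Put
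\[
\cR:=(I\times J)\setminus D^+,\qquad\cE:=\cC\setminus\cR,\qquad\text{so that}\quad|\cE|\le(2r+4)n\le\eps N .
\]

We claim that Lemma~\ref{lem:swap} applies with $t\ge\kappa(r+1)n$. If $r\ge1$, the larger family gives $t\ge(n-4)r/2$. If $r=0$, then $\norm{\theta_{D_q}}_\TT>2\delta$ for some $q$, since $\theta\notin\fM$. In this case we pair each cell $c$ of $D_q$ with its right-hand neighbor $c'$. In all but a bounded number of rows, $c'$ exists and neither cell is on the other diagonal. Then $x_c-x_{c'}$ is $\theta_{D_q}$ plus a difference of two column variables, so $\norm{x_c-x_{c'}}_\TT>\delta$. This proves the claim, and hence
\begin{align}\label{eq:gain}
|F|\le e^{-\kappa(r+1)\log^2n}\max_\cU|F_\cU|.
\end{align}

With suitable lifts, and up to a common additive vector, $x_{(i,j)}=u_i+w_j$ on $\cR$. For any $a\in\R^K$,
\[
\sum_{(i,j)\in I\times J}|u_i+w_j-a|^2=|J|\sum_i|u_i|^2+|I|\sum_j|w_j|^2+|I||J||a|^2 .
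\]
The cells of $D^+$ contribute at most $12\big(\sum_i|u_i|^2+\sum_j|w_j|^2+|I||a|^2\big)$ to this sum. Taking $a=\bar x$, we get
\[
\sum_{c\in\cR}|x_c-\bar x|^2\ge(n-2r-12)\Big(\sum_i|u_i|^2+\sum_j|w_j|^2\Big).
\]
Also $\sum_\cR|x_c|^4\le8n(\sum_i|u_i|^4+\sum_j|w_j|^4)$. By Lemma~\ref{lem:rest}, there are constants $C_0,C_1$, independent of $\gamma$, such that
\begin{align}\label{eq:rest}
\max_\cU|F_\cU|\le C\varphi(u)\varphi(w),\qquad\varphi(u):=\exp\Big(-\frac\lambda2\sum_i|u_i|^2+C_0n\sum_i|u_i|^4\Big),
\end{align}
where $\lambda:=n-C_1(r+1)$. We fix $\gamma$ so small that the factor $1-C|\cE|/N$ in Lemma~\ref{lem:rest} is positive and $\lambda,|I|,|J|\ge n/2$.

\emph{Step 3: Integration.} Fix the two families of pairs. The bounds \eqref{eq:gain} and \eqref{eq:rest} do not involve the variables of the paired lines or of the diagonals. By Lemma~\ref{lem:quartic}, the corresponding part of the integral is at most
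\[
Ce^{-\kappa(r+1)\log^2n}\,J_{|I|}(\lambda)\,J_{|J|}(\lambda).
\]
For $n-2r\le m\le n$, we have
\[
\frac{J_m(\lambda)}{J_n(n)}\le\big(Vn^{K/2}\big)^{n-m}\Big(\frac n\lambda\Big)^{Kn/2}\le n^{C(r+1)},
\]
because $V\le n^C$ and $n/\lambda\le1+2C_1(r+1)/n$. Moreover, $J_n(n)^2\le n^CG_n$ by \eqref{eq:G}. There are at most $(2n^2)^r$ choices of families with $r$ pairs in total. So the $\theta\notin\fM$ with $r\le\gamma n$ contribute at most
\[
G_n\sum_{r\ge0}n^{C(r+1)}e^{-\kappa(r+1)\log^2n}.
\]
Together with Step~1, this proves the proposition.
\end{proof}

\section{Proofs of the enumeration results}\label{sec:major}

\subsection{The Gaussian measure}

In this section, $\P$ and $\E$ refer to the Gaussian law of $(u,w,z)\in H_n\times H_n\times(\R^K)^2$ with density proportional to $\exp(-\frac12\sum_c|x_c|^2)$, where $x$ is given by \eqref{eq:x}. We regard $\fM$ as an event in this space. By \eqref{eq:quadratic}, the coordinates of $u_i$, $w_j$ and $z_q$ have variance $O(1/n)$, so
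\begin{align}\label{eq:tail}
\P(\fM^c)\le e^{-\kappa\log^2n}.
\end{align}
Put $y(c,v):=x_c\cdot W(v)$. Then $Py=0$ and $N\Psi_2(y)=\frac12\sum_c|x_c|^2$. On $\fM$ we have $\norm y_*\le C\delta$. Combining \eqref{eq:inversion}, \eqref{eq:Fper}, \eqref{eq:cluster}, Proposition~\ref{prop:minor} and Theorem~\ref{thm:partition}, we obtain
\begin{align}\label{eq:master}
\frac{M_K(n)}{N!\,G_n}=\E\Big[\exp\Big(N\sum_{k\ge3}\mathrm i^k\Psi_k(y)-\frac1{2N}\sum_c|x_c|^2+O(\delta^3)\Big);\ \fM\Big]+O\big(e^{-\kappa\log^2n}\big).
\end{align}
The term $-\frac1{2N}\sum_c|x_c|^2$ comes from the determinant.

We use the following standard consequences of hypercontractivity \cite[Theorems~5.10 and~6.7]{Janson}. If $Z$ is a polynomial of bounded degree in Gaussian variables, then $\norm Z_{L^p}\le C_p\norm Z_{L^2}$ for every finite $p$. If, in addition, $\norm Z_{L^2}=O(n^{-1/2})$, then $\P(|Z|>1)\le\exp(-n^{\kappa})$. We write $O_*(a)$ for such a polynomial with $L^2$ norm $O(a)$. Thus $O_*(a)\,O_*(a')=O_*(aa')$.

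\begin{lemma}\label{lem:exp}
Let $Z=O_*(n^{-1/2})$ be real, and suppose that $|Z|\le C\log^4n$ on $\fM$. Then
\[
\E\big|e^Z\1_\fM-1-Z-\tfrac12Z^2\big|=O(n^{-3/2}).
\]
\end{lemma}

\begin{proof}
On $\fM\cap\{|Z|\le1\}$, the integrand is at most $|Z|^3$, whose mean is $O(n^{-3/2})$. The contribution of $e^Z$ on $\fM\cap\{|Z|>1\}$ is at most $\exp(C\log^4n-n^\kappa)$. Finally, the contribution of $1+Z+Z^2/2$ on $\fM^c\cup\{|Z|>1\}$ is smaller than any power of $n$, by \eqref{eq:tail} and the Cauchy--Schwarz inequality.
\end{proof}

The $K$ coordinates of $x$ are independent. Each is a standard Gaussian vector in the $2n$-dimensional subspace of $\R^\cC$ spanned by the functions $\1_\ell-\frac1n$. Its covariance $\Pi$ is the orthogonal projection onto this subspace. The centered row functions contribute $\frac1n\1(c,c'\text{ share a row})-\frac1N$ to $\Pi(c,c')$, and similarly for columns. The Gram matrix of $d_1,d_2$ has inverse $\frac1nI+O(n^{-2})$. Hence
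\begin{align}\label{eq:Pi}
\Pi(c,c')=\frac{\#\{\ell:c,c'\in\ell\}}n+O(n^{-2}),\qquad\sum_c\Pi(c,c)=2n .
\end{align}

\begin{lemma}\label{lem:LLN}
Let $f$ be a polynomial on $\R^K$ with bounded degree and coefficients, and let $g$ be a standard Gaussian vector in $\R^K$. Then
\[
\frac1N\sum_cf(\sqrt n\,x_c)=\E f(\sqrt2\,g)+O_*(n^{-1/2}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Pi}, $n\Pi(c,c)$ is bounded, and it equals $2+O(1/n)$ off the diagonals. So the means of the two sides differ by $O(1/n)$. By Wick's formula, the covariance of the terms indexed by $c$ and $c'$ is $O(n|\Pi(c,c')|)$. Since $\sum_{c,c'}|\Pi(c,c')|=O(n^2)$, the variance of the average is $O(1/n)$.
\end{proof}

\subsection{Multimagic squares}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:multi}}]
The first claim is part of Lemma~\ref{lem:admissible}. Let $n$ be admissible. By Proposition~\ref{prop:expansion}, the exponent in \eqref{eq:master} equals
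\begin{align}\label{eq:exponent}
-\mathrm iN\Psi_3(y)+N\Psi_4(y)+O(N\delta^5)\quad\text{on }\fM,\qquad\text{where }N\delta^5=n^{-1/2}\log^5n .
\end{align}

\emph{Step 1: The quartic term.} Let $\omega:=\frac1N\sum_v|W(v)|^4$. By \eqref{eq:psi234} and the definition of $P$,
\[
N\Psi_4=\frac N{24}\av{y^4}-\frac18\Big[\sum_c|x_c|^4+\sum_v\Big(\frac1N\sum_cy(c,v)^2\Big)^2-N\av{y^2}^2\Big].
\]
By Lemma~\ref{lem:LLN}, the following hold up to errors $O_*(n^{-1/2})$, uniformly in $v$:
\[
N\av{y^4}=12\,\omega,\qquad\sum_c|x_c|^4=4K(K+2),\qquad\frac nN\sum_cy(c,v)^2=2|W(v)|^2,\qquad n\av{y^2}=2K .
\]
Therefore
\[
N\Psi_4=\frac\omega2-\frac18\big[4K(K+2)+4\omega-4K^2\big]+O_*(n^{-1/2})=-K+O_*(n^{-1/2}).
\]
On $\fM$ we have $|N\Psi_4|\le CN\delta^4=C\log^4n$. Lemma~\ref{lem:exp} with $Z=N\Psi_4+K$ gives
\begin{align}\label{eq:quarticlimit}
\E\big|e^{N\Psi_4}\1_\fM-e^{-K}\big|=O(n^{-1/2}).
\end{align}

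\emph{Step 2: The cubic term.} Let $t_{jkl}:=\frac1N\sum_vW_j(v)W_k(v)W_l(v)$. Let $t(\cdot,\cdot,\cdot)$ be the corresponding symmetric trilinear form on $\R^K$, and put $T(a):=t(a,a,a)$. Then $N\Psi_3=\frac16\sum_cT(x_c)$. By \eqref{eq:legendre}, $\sum_{j,k,l}t_{jkl}^2=\tau_K+O(1/N)$.

The last two terms in \eqref{eq:x} are $O_*(n^{-1/2})$ on the diagonals and $O_*(n^{-3/2})$ elsewhere, while $u_i+w_j=O_*(n^{-1/2})$. Removing them therefore changes $\sum_cT(x_c)$ by $O_*(n^{-1/2})$. Since $\sum_iu_i=\sum_jw_j=0$, the mixed terms in $\sum_{i,j}T(u_i+w_j)$ vanish. Hence
\[
\sum_cT(x_c)=n\sum_iT(u_i)+n\sum_jT(w_j)+O_*(n^{-1/2}).
\]
We may write $u_i=(g_i-\bar g)/\sqrt n$, where the $g_i$ are independent standard Gaussian vectors with sample mean $\bar g$. Then $\bar g=O_*(n^{-1/2})$ and $\sum_ig_ig_i^\top=nI+O_*(n^{1/2})$, so
\begin{align*}
n\sum_iT(u_i)&=n^{-1/2}\Big[\sum_iT(g_i)-3\sum_it(g_i,g_i,\bar g)+2nT(\bar g)\Big]\\
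&=n^{-1/2}\sum_i\widetilde T(g_i)+O_*(n^{-1/2}),
\end{align*}
where $\widetilde T(a):=T(a)-3\sum_{j,k}t_{jjk}a_k$. By Wick's formula, $\widetilde T(g_1)$ has mean zero and variance $6\sum t_{jkl}^2$. The same representation holds for $w$, which is independent of $u$. It follows that
\begin{align}\label{eq:cubiclimit}
\E e^{-\mathrm iN\Psi_3}=\Big(\E\exp\Big(-\frac{\mathrm i\,\widetilde T(g_1)}{6\sqrt n}\Big)\Big)^{2n}+O(n^{-1/2})=e^{-\tau_K/6}+O(n^{-1/2}).
\end{align}

Since $\Psi_3(y)$ is real, \eqref{eq:exponent}, \eqref{eq:quarticlimit} and \eqref{eq:cubiclimit} show that the right-hand side of \eqref{eq:master} is $e^{-K-\tau_K/6}+O(n^{-1/2}\log^5n)$. Together with \eqref{eq:G}, this proves \eqref{eq:multi}, and hence also Corollary~\ref{cor:existence}.
\end{proof}

\subsection{Magic squares}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:magic}}]
Let $K=1$, so that $y(c,v)=x_cW(v)$ with scalar factors. Write
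\[
\mu_k:=\frac1N\sum_cx_c^k,\qquad\omega_k:=\frac1N\sum_vW(v)^k,\qquad S:=\sum_cx_c^2,\qquad Q:=\sum_cx_c^4-\frac{3S^2}N .
\]
Then $\mu_1=0$, $\omega_2=1$, $\omega_4=\frac95+O(1/N)$, and $\omega_k=0$ for odd $k$.

\emph{Step 1: The exponent.} The reflection $v\mapsto N-1-v$ permutes the columns of $y$ and turns it into $-y$. So $\Psi$ is even along $y$, and $\Psi_k(y)=0$ for odd $k$. In Proposition~\ref{prop:expansion} we have
\[
s_2=\tfrac12\big(x^2+\mu_2(W^2-1)\big),\qquad s_3=\tfrac16\mu_3(W^3-3W).
\]
Substituting into \eqref{eq:psi234} and \eqref{eq:psi6} gives
\begin{align*}
N\Psi_4&=\frac{\omega_4-3}{24}\,Q-\frac{S^2}{4N},\\
\Psi_6&=\frac{\omega_6-15\omega_4+30}{720}\,\mu_6-\frac{\omega_6-7\omega_4+6}{48}\,\mu_4\mu_2+\frac{\omega_6-3\omega_4+2}{24}\,\mu_2^3-\frac{\omega_6-6\omega_4+9}{72}\,\mu_3^2 .
\end{align*}
By Lemma~\ref{lem:LLN}, $n^{k/2}\mu_k$ equals $2,0,12,120$ for $k=2,3,4,6$, respectively, up to $O_*(n^{-1/2})$. With these values, the terms containing $\omega_4$ and $\omega_6$ cancel, and
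\begin{align}\label{eq:six}
N\Psi_6=\frac8{3n}+O_*(n^{-3/2}),\qquad\frac S{2N}=\frac1n+O_*(n^{-3/2}).
\end{align}
Since $N\delta^8=O(\delta^3)$, the exponent in \eqref{eq:master} is $-1+Z+O(\delta^3)$ on $\fM$, where
\begin{align}\label{eq:Z}
Z:=-\frac Q{20}+\Big(1-\frac{S^2}{4N}\Big)-N\Psi_6-\frac S{2N}.
\end{align}
Note that $|Z|\le C\log^4n$ on $\fM$.

\emph{Step 2: The first two moments of $Z$.} Let $\pi_c:=\Pi(c,c)$, and introduce the Hermite sums
\[
Y_2:=\sum_c(x_c^2-\pi_c)=S-2n,\qquad Y_4:=\sum_c\big(x_c^4-6\pi_cx_c^2+3\pi_c^2\big).
\]
They are centered and uncorrelated, and $\E Y_k^2=k!\sum_{c,c'}\Pi(c,c')^k$ for $k=2,4$. There are $2n^3+O(n^2)$ ordered pairs of distinct cells on a common line. So \eqref{eq:Pi} gives
\[
\E Y_2^2=4n,\qquad\E Y_4^2=\frac{48}n+O(n^{-2}).
\]
Let $a_c:=\pi_c-2/n$. By \eqref{eq:Pi}, $\sum_ca_c=0$ and $\sum_ca_c^2=2/n+O(n^{-2})$, with the main term coming from the diagonal cells. Hence $\sum_c\pi_c^2=4+2/n+O(n^{-2})$. The centered variable $R:=\sum_ca_c(x_c^2-\pi_c)$ satisfies
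\[
\E R^2=2\sum_{c,c'}a_ca_{c'}\Pi(c,c')^2\le2\sum_ca_c^2\sum_{c'}\Pi(c,c')^2=2\sum_ca_c^2\pi_c=O(n^{-2}).
\]
Now $\sum_cx_c^4=Y_4+\frac{12}nY_2+6R+3\sum_c\pi_c^2$, and therefore
\[
Q=Y_4+6R+\frac6n-\frac{3Y_2^2}N+O(n^{-2}),\qquad1-\frac{S^2}{4N}=-\frac{Y_2}n-\frac{Y_2^2}{4N}.
\]
The means of these two quantities are $-6/n+O(n^{-2})$ and $-1/n$. With \eqref{eq:six} and \eqref{eq:Z}, we obtain $Z=-\frac1{20}Y_4-\frac1nY_2+O_*(1/n)$ and
\begin{align*}
\E Z&=\Big(\frac3{10}-1-\frac83-1\Big)\frac1n+O(n^{-3/2})=-\frac{131}{30n}+O(n^{-3/2}),\\
\E Z^2&=\Big(\frac{48}{400}+4\Big)\frac1n+O(n^{-3/2})=\frac{103}{25n}+O(n^{-3/2}).
\end{align*}

\emph{Step 3: Conclusion.} By Lemma~\ref{lem:exp} and \eqref{eq:master},
\[
\frac{M_1(n)}{N!\,G_n}=e^{-1}\Big(1+\E Z+\tfrac12\E Z^2+O(\delta^3)\Big)=e^{-1}\Big(1-\frac{173}{75n}+O(\delta^3)\Big).
\]
By \eqref{eq:G}, $G_n=n\big(6/(\pi n^5)\big)^n\big(1+1/n+O(n^{-2})\big)$. Since $1-\frac{173}{75}=-\frac{98}{75}$ and $\delta^3=n^{-3/2}\log^3n$, this proves \eqref{eq:magic}.
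\end{proof}

\end{document}
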